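\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation and Terminology}
\newtheorem*{convention*}{Convention}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Alb}{Alb}
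\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Building blocks of endomorphisms]{Building blocks of non-isomorphic surjective endomorphisms of normal projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a surjective endomorphism of degree greater than one of a normal projective variety $X$ in characteristic zero. Suppose $f$ is $\delta$-primitive, that is, no iterate descends to a variety of smaller positive dimension with the same first dynamical degree. We prove that, after iteration, $f$ is either polarized or a family of quasi-abelian endomorphisms over a pointwise fixed base. This settles the Dream Building Blocks conjecture of Meng and Zhang, in a sharper form, with no restriction on the dimension or the singularities.

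As an application, when $X$ is $\Q$-factorial and log canonical, every birational minimal model program of $X$ is $f$-equivariant after iteration. Meng and Zhang proved this, and their conjecture, for smooth threefolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are defined over an algebraically closed field of characteristic $0$.

Let $f:X\to X$ be a surjective endomorphism of a normal projective variety. We call $f$ \emph{non-isomorphic} if $\deg f>1$. Its \emph{first dynamical degree} $\delta_f$ is the spectral radius of $f^*$ on $\N^1(X)$. One would like to reduce questions about $f$ to lower dimension, by an equivariant fibration that keeps $\delta_f$ or by an equivariant minimal model program (MMP), and to know which endomorphisms are left when no reduction is possible.

Meng and Zhang \cite{MZ23} carried this out for smooth threefolds. Their first theorem says that an MMP can fail to be equivariant only in the presence of a fibration which keeps $\delta_f$. We extend it to all dimensions and to log canonical (lc) singularities.

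\begin{theorem}\label{thmA}
Let $f$ be a non-isomorphic surjective endomorphism of a $\Q$-factorial lc projective variety $X$. Then at least one of the following holds.
\begin{enumerate}
\item Every $K_X$-negative extremal ray is $f_*$-periodic, and every finite sequence of divisorial contractions and flips starting from $X$ is $f$-equivariant after iteration.
\item After iteration, $f$ descends along a dominant rational map $X\dashrightarrow Y$ with $0<\dim Y<\dim X$ and $\delta_{f|_Y}=\delta_f$.
\end{enumerate}
\end{theorem}

We use the terminology of \cite[Definition 1.2]{MZ23}.

\begin{definition}
Let $f$ be a surjective endomorphism of a normal projective variety $X$.
\begin{enumerate}
\item $f$ is \emph{$\delta$-imprimitive} if it satisfies Theorem \ref{thmA}(2), and \emph{$\delta$-primitive} otherwise.
\item $f$ is \emph{weakly $\delta$-imprimitive} if it has a $\delta$-imprimitive lift to a finite cover of $X$.
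\item $f$ is \emph{strongly imprimitive} if an iterate fixes a non-constant rational function.
\item $f$ is \emph{quasi-abelian} if an iterate lifts along a finite surjective morphism $A\to X$, \'etale in codimension $1$, from an abelian variety.
\item $f$ is \emph{polarized} if $f^*H\sim qH$ with $H$ ample and $q>1$.
\end{enumerate}
\end{definition}

Theorem \ref{thmA} is a consequence of the following structure theorem, which is our main result.

\begin{theorem}\label{thmB}
Let $f$ be a $\delta$-primitive non-isomorphic surjective endomorphism of a normal projective variety $X$. Then, after iteration, one of the following holds.
\begin{enumerate}
\item $f$ is polarized.
\item There is a dominant rational map $\pi:X\dashrightarrow Y$ with $\pi\circ f=\pi$ and $0\le\dim Y<\dim X$, such that the general fibre is irreducible and $f$ is quasi-abelian on the normalization of its closure.
\end{enumerate}
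\end{theorem}

In case (2), $f$ is quasi-abelian if $Y$ is a point and strongly imprimitive otherwise. The second possibility does occur, see Example \ref{ex}. So we obtain:

\begin{corollary}\label{corC}
Every non-isomorphic surjective endomorphism of a normal projective variety is $\delta$-imprimitive, strongly imprimitive, quasi-abelian, or polarized after iteration.
\end{corollary}

The Dream Building Blocks conjecture \cite[Conjecture 1.4]{MZ23} is this statement with ``weakly $\delta$-imprimitive'' as the first alternative. Thus the conjecture holds, and the finite cover which it allows is unnecessary.

\begin{remark}
The closest earlier results known to us are the following.
\begin{enumerate}
\item The conjecture holds for normal surfaces and for smooth threefolds \cite[Theorems 3.5 and 1.3]{MZ23}.
\item Meng, Wang and Yang \cite{MWY25} construct polarized quotients with the same $\delta_f$ for certain smooth Mori fibre spaces over abelian varieties or over varieties of Picard number one.
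\item The MMP is equivariant when $X$ has a polarized or int-amplified endomorphism \cite{MZ18,MZ20}.
\item Nakayama and Zhang \cite{NZ09} describe the building blocks of \'etale endomorphisms of manifolds, assuming the existence of good minimal models.
\end{enumerate}
\end{remark}

The Kawaguchi--Silverman conjecture (KSC) predicts that, over $\overline{\Q}$, a point with Zariski dense orbit has arithmetic degree $\delta_f$. Meng and Zhang observed that their conjecture has the following consequence.

\begin{corollary}\label{corD}
If KSC holds for automorphisms of projective varieties of dimension less than $N$, then it holds for non-isomorphic surjective endomorphisms in dimension $N$. In particular, it holds for those of all projective threefolds, singular or not.
\end{corollary}

The proof of Theorem \ref{thmB} uses neither the MMP nor abundance. We take an equivariant fibration with base of the largest possible dimension and study its fibres. If the horizontal ramification divisor moves, bend and break shows that $f$ is polarized (Section \ref{sec-ram}). Otherwise the fibres along an orbit form a tower of covers which are \'etale in codimension $1$ outside a divisor. We construct a finite measure that descends through the whole tower (Section \ref{sec-meas}). It yields a metric on the universal cover with non-discrete isometry group, and this forces the fibres to be birationally quotients of tori or abelian varieties (Section \ref{sec-cov}). Such fibres are treated in Section \ref{sec-split}.

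Several ideas come from earlier work. The use of the orbit of the ramification divisor is from \cite[Sections 4 and 6]{MZ23}. Log discrepancies under endomorphisms are studied in \cite{BdFF12,BH14}. Our energy estimate is modelled on the Sobolev space of Dinh and Sibony \cite{DS06}. Non-discrete isometry groups of universal covers are the subject of \cite{FW08}, and van Limbeek \cite{vL18} obtains torus actions from the deck groups of towers of regular self-covers. The results that we quote are stated where they are used. One of them, \cite[Theorem A]{CDY22}, is quoted from the arXiv version.

\section{Preliminaries}

\begin{convention*}
By spreading out and specializing (with Lemma \ref{lem-model}(1)), the hypotheses and conclusions of Theorems \ref{thmA} and \ref{thmB} are insensitive to extensions of algebraically closed fields. So we work over $\C$. Both theorems are clear for curves, so we assume $N:=\dim X\ge2$.
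\end{convention*}

\begin{notation*}
Let $f$ be a surjective endomorphism of a normal projective variety $X$, and $H$ an ample divisor. Then $f$ is finite, and $f^*$ is an automorphism of $\N^1(X)$ which maps the ample cone onto itself. The ramification divisor $R_f$ satisfies $K_X=f^*K_X+R_f$ and $R_{f^s}=\sum_{i<s}(f^i)^*R_f$.

For an effective Weil divisor $P$, let $\kappa(X,P)$ be the transcendence degree of the field generated by the rational functions with poles in $\Supp P$. If it equals $N$, then $P$ is \emph{big}: $P-\epsilon H$ is $\Q$-linearly equivalent to an effective divisor for some $\epsilon>0$.

A \emph{fibration} is a dominant rational map $\pi:X\dashrightarrow Y$ such that $\C(Y)$ is algebraically closed in $\C(X)$. It is \emph{equivariant} if $f^*\C(Y)\subseteq\C(Y)$. A subvariety is \emph{horizontal} if it dominates $Y$ and \emph{vertical} otherwise. The horizontal part of a divisor $P$ is $P^h$. The endomorphism of a point has $\delta=1$.

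We write $H^1(X)$ and $\Alb(X)$ for the rational cohomology group and the Albanese variety of a resolution of $X$.
\end{notation*}

\begin{lemma}\label{lem-model}
Let $\pi:X\dashrightarrow Y$ be an equivariant fibration.
\begin{enumerate}
\item We may choose $Y$ normal and projective so that $g:=f|_Y$ is a morphism. Then $f$ lifts to the normalized graph of $\pi$.
\item Suppose $\pi$ and $g$ are morphisms. Let $Z$ be a horizontal subvariety with $f^{-1}(Z)=Z$. Then there is a $g$-equivariant birational morphism $Y'\to Y$ such that the strict transform of $Z$ in the normalized main component of $X\times_YY'$ is equi-dimensional over $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is the Chow reduction \cite[Theorem 4.19]{Nak10}; see \cite[Theorem 4.4]{MZ23}.

For (2) we use the same construction. For general $y$ we have $f(Z_y)=Z_{g(y)}$, and monodromy permutes the components of $Z_y$ transitively. So $f_*[Z_y]=c[Z_{g(y)}]$ for a fixed integer $c>0$. Let $Y'$ be the normalized graph of $y\mapsto[Z_y]\in\Chow(X)$. The morphism $j:Y'\to Y\times\Chow(X)$, $y\mapsto(y,c[Z_y])$, is finite, and $j\circ g$ is the morphism $y\mapsto(g(y),f_*[Z_y])$. By Zariski's main theorem, $g$ is a morphism on $Y'$.
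\end{proof}

\begin{lemma}\label{lem-delta}
\begin{enumerate}
\item For an equivariant fibration with general fibre $X_y$ of dimension $r>0$, we have $\delta_f=\max\{\delta_g,\delta_{f|\pi}\}$, where $\delta_{f|\pi}=\lim((f^n)^*H\cdot H^{r-1}\cdot X_y)^{1/n}$. These numbers are preserved by equivariant generically finite dominant maps.
\item If $X\dashrightarrow Y\times W$ is generically finite onto its image and is equivariant for $f$ and a product $g\times h$ of surjective endomorphisms, then $\delta_f\le\max\{\delta_g,\delta_h\}$.
\item Suppose $H^1(X)\ne0$, and let $\rho$ be the spectral radius of $f^*$ on it. Then $\delta_{f|_{\Alb(X)}}=\rho^2\le\delta_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is the product formula \cite{DN11}. In (2), the image is an invariant subvariety of $Y\times W$. The equality in (3) follows from $H^{1,1}=H^{1,0}\otimes H^{0,1}$ on $\Alb(X)$. For the inequality, take a holomorphic $1$-form $\xi$ which is an eigenvector and bound $\sqrt{-1}\,\xi\wedge\bar\xi$ by a K\"ahler form.
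\end{proof}

\begin{lemma}\label{lem-cl}
The Weil divisor class group $\Cl(X)$ contains the dual $\Cl^0(X)$ of $\Alb(X)$ as an $f^*$-stable subgroup with finitely generated quotient. In particular, $f^*|_{\Cl(X)_\Q}$ is annihilated by a non-zero polynomial. For any norm on $(\Cl(X)/\Cl^0(X))_\R$ there is $C>0$ such that $\|P\|\le C\,P\cdot H^{N-1}$ for all effective $P$.
\end{lemma}

\begin{proof}
Let $\wh X\to X$ be a resolution. Then $\Cl(X)$ is the quotient of $\Pic(\wh X)$ by the exceptional divisors, which are numerically independent. So $\Pic^0(\wh X)$ embeds in it. The Albanese map is a morphism on $X_{\rm reg}$, so $f^*$ acts on this subgroup as the dual of $f|_{\Alb(X)}$.

Take $H$ very ample. A prime divisor $P$ of degree $d$ lies on a hypersurface of degree $d$ not containing $X$. So its strict transform $\wh P$ and $dH-\wh P$ are both pseudo-effective. Hence $\wh P/d$ lies in a fixed compact subset of $\N^1(\wh X)$.
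\end{proof}

\begin{setting}\label{set}
Let $f$ be non-isomorphic and $\delta$-primitive. Among the fibrations $\pi:X\dashrightarrow Y$ with $\dim Y<N$ which are equivariant for some iterate, choose one with $\dim Y$ maximal. We iterate $f$ and replace $X$ by the normalized graph, so that $\pi$ and $g=f|_Y$ are morphisms. If $Y$ is a point, $X$ is unchanged. Put
$$r:=N-\dim Y,\qquad e:=\deg f/\deg g.$$
We have $\delta_f>\delta_g\ge1$.

Fix a countable algebraically closed field of definition $k_0\subset\C$, to be enlarged when needed. A point $y\in Y(\C)$ is \emph{generic} if it lies on no proper subvariety defined over $k_0$. Generic points are conjugate under $\Aut(\C/k_0)$, and their images and preimages under $g$ are generic. For generic $y$, the fibre $X_y$ is a normal variety and $f:X_y\to X_{g(y)}$ is finite of degree $e$.
\end{setting}

Setting \ref{set} is in force until the end of Section \ref{sec-proof}. We use it through the next two lemmas.

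\begin{lemma}\label{lem-field}
Let $L\subseteq\C(X)$ be a subfield containing $\C$ and stable under an iterate of $f^*$. Then either $L\subseteq\C(Y)$ or $\C(X)$ is finite over $L$.
\end{lemma}

\begin{proof}
We may iterate $f$ and assume $L=\C(W)$ for an equivariant fibration. If $L\not\subseteq\C(Y)$, then $X\dashrightarrow Y\times W$ is generically finite by the maximality of $\dim Y$. Lemma \ref{lem-delta} and $\delta_f>\delta_g$ give $\delta_{f|_W}=\delta_f$. So $\dim W=N$.
\end{proof}

Suppose a fibration $\psi_y$ of $X_y$ is given for every generic $y$. We call the collection \emph{canonical} if it is compatible with conjugation by $\Aut(\C/k_0)$ and $f$ maps general fibres of $\psi_y$ into fibres of $\psi_{g(y)}$. By the first condition, all $\psi_y$ have the same relative dimension. So the second is equivalent to asking that $\psi_y$ contracts each component of the preimage of a general fibre of $\psi_{g(y)}$.

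\begin{lemma}\label{lem-can}
Canonical fibrations are either all constant or all birational.
\end{lemma}

\begin{proof}
The closure in $X_y\times X_y$ of the equivalence relation defined by $\psi_y$ is stable under $\Aut(\C/k_0(y))$. So it is defined over $k_0(y)\cong k_0(Y)$, and the $\psi_y$ are the restrictions of one fibration $X\dashrightarrow W$ over $Y$. This fibration is equivariant. Hence $\dim W$ is $\dim Y$ or $N$.
\end{proof}

\section{Moving ramification divisors}\label{sec-ram}

This section produces the polarized building blocks. Its main result is the following.

\begin{theorem}\label{thm-ram}
Suppose $\kappa(X,R_{f^s}^h)>0$ for some $s>0$. Then $Y$ is a point and $f$ is polarized after iteration.
\end{theorem}

By a \emph{nef product} we mean a product $\alpha=L_1\cdots L_{N-1}$ of nef classes, viewed as a linear form on Weil divisors. Then $f_*\alpha:=(\deg f)\prod(f^*)^{-1}L_i$ is a nef product, and $P\cdot f_*\alpha=f^*P\cdot\alpha$.

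\begin{lemma}\label{lem-bb}
Let $D\not\equiv0$ be a nef class with $f^*D\equiv\lambda D$. Suppose there are nef products $\alpha_j$ with $H\cdot\alpha_j=1$, $-K_X\cdot\alpha_j>c>0$ and $D\cdot\alpha_j\to0$. Then there is an equivariant fibration $X\dashrightarrow W$ with $0<\dim W<N$ and $\delta_{f|_W}\ge\lambda$.
\end{lemma}

\begin{proof}
After a perturbation, the factors of $\alpha_j$ are ample and rational. Then a multiple of $\alpha_j$ is represented by a smooth curve $C\subset X_{\rm reg}$ through a given general point $x$. By the theorem of Miyaoka and Mori \cite[II.5.8]{Kol96}, for any nef $M$ there is a rational curve $\ell\ni x$ with $M\cdot\ell\le2N(M\cdot C)/(-K_X\cdot C)$. Choose $t_j\to\infty$ with $t_jD\cdot\alpha_j\le1$. We get curves $\ell_j\ni x$ with $(H+t_jD)\cdot\ell_j\le4N/c$. They have finitely many numerical classes, so $D\cdot\ell_j=0$ for $j\gg0$.

Let $X\dashrightarrow W$ be the nef reduction of $D$ (\cite{BCE02}; see \cite{Leh14} for real coefficients). It contracts exactly the $D$-trivial curves through a very general point, and $D$ is numerically trivial on its general fibre. So it is equivariant and $0<\dim W<N$. By \cite[Theorem 1.3]{Leh15}, on suitable birational models, a nef class which is numerically trivial on the general fibre is the positive part of the divisorial Zariski decomposition of a class pulled back from the base. Hence, on the model of Lemma \ref{lem-model}(1), $H_W-D$ is pseudo-effective for some ample divisor $H_W$ on $W$. Therefore $\lambda^nD\cdot H^{N-1}\le(f^n)^*H_W\cdot H^{N-1}$, and $\lambda\le\delta_{f|_W}$.
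\end{proof}

The next lemma is a version of an argument of Dinh and Sibony \cite{DS04}.

\begin{lemma}\label{lem-hodge}
Let $D$ and $B$ be non-zero nef eigenvectors of $f^*$ with different eigenvalues $\lambda$ and $\lambda'$. Let $\nu$ be the numerical dimension of $D$. Then $\nu<N$ and $D^\nu\cdot B\cdot H^{N-\nu-1}>0$.
\end{lemma}

\begin{proof}
Let $j\le N-1$ be maximal with $D^j\cdot B\cdot H^s>0$, where $s=N-j-1$. Suppose $j<\nu$. For an ample class $A$ put
$$t(A):=(D^{j+1}\cdot A^s)/(D^j\cdot B\cdot A^s)>0.$$
The projection formula gives $t(f^*A)=(\lambda'/\lambda)\,t(A)$. We get a contradiction by showing that $t$ is constant.

This is clear if $s=0$. Otherwise, let $q(x,x')=D^j\cdot A^{s-1}\cdot x\cdot x'$ and $x=D-t(A)B$. Then $q(x,A)=0$. Also $q(x,x)\ge0$, because $q(D,B)=0$. By the Hodge index theorem, $q$ is negative semi-definite on $A^\perp$. So $x\in\ker q$, which says that the differential of $t$ vanishes at $A$.
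\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ram}]
The functions with poles in some $\Supp R^h_{f^s}$ generate an $f^*$-stable field which is not contained in $\C(Y)$. By Lemma \ref{lem-field}, $R_f$ is big after iteration.

Suppose $\dim Y>0$. By the Perron--Frobenius theorem, there are non-zero nef classes $D$ and $B$ with eigenvalues $\delta_f$ and $\delta_g$, where $B$ is pulled back from $Y$. Put $\alpha=D^\nu\cdot H^{N-\nu-1}$. Then $D\cdot f^n_*\alpha=0$ for all $n$, and $B\cdot\alpha>0$ by Lemma \ref{lem-hodge}. As $R_f$ is big and $\delta_g\ge1$, there is $\epsilon>0$ such that
$$K_X\cdot f^n_*\alpha=K_X\cdot\alpha-\sum_{i<n}R_f\cdot f^i_*\alpha\le K_X\cdot\alpha-n\epsilon B\cdot\alpha.$$
This is negative for large $n$. Lemma \ref{lem-bb}, applied to a constant sequence, shows that $f$ is $\delta$-imprimitive. So $Y$ is a point.

Put $a_n=(f^n)^*H\cdot H^{N-1}$, which is comparable to the norm of $(f^n)^*$ on $\N^1(X)$. Put $\alpha_n=f^n_*(H^{N-1})/a_n$. Since $a_i\ge1$ and $a_n=O(a_{n-1})$,
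$$-K_X\cdot\alpha_n\ge\Big(\epsilon\sum_{i<n}a_i-K_X\cdot H^{N-1}\Big)/a_n$$
is bounded below by a positive constant for large $n$. Let $\iota$ be the smallest modulus of an eigenvalue of $f^*$. It has a nef eigenvector $D$, by the Perron--Frobenius theorem for $(f^*)^{-1}$. By Lemma \ref{lem-bb} and the maximality of $\dim Y$, no subsequence of $D\cdot\alpha_n$ tends to $0$. So $a_n=O(\iota^n)$.

Thus $f^*/\iota$ generates a relatively compact group. Averaging $H$ over its closure gives an ample class with eigenvalue $\iota$, and $\iota^N=\deg f$. So $(f^N)^*$ has a rational ample eigenvector with eigenvalue $\deg f$. By \cite[Proposition 1.1]{MZ18}, $f^N$ is polarized.
\end{proof}

\section{Invariant measures on the fibres}\label{sec-meas}

Sections \ref{sec-meas}--\ref{sec-split} deal with the following situation.

\begin{setting}\label{set2}
There is a reduced horizontal divisor $\Delta$, possibly zero, with $f^{-1}(\Delta)=\Delta\supseteq\Supp R_f^h$. Put $U:=X_{\rm reg}\setminus\Delta$. Let $y$ be generic. By the purity of the branch locus, $f:X_y\to X_{g(y)}$ is \'etale over $U_{g(y)}$. The preimage of $U_{g(y)}$ is open in $U_y$ with complement of codimension at least $2$. So $f$ embeds $\pi_1(U_y)$ in $\pi_1(U_{g(y)})$ with index $e$.
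\end{setting}

We say that an object on $X_y$ \emph{descends} if for every $n$ it is the pullback by $f^n$ of an object on $X_{g^n(y)}$. The aim of this section is:

\begin{theorem}\label{thm-meas}
Suppose $e>1$. For generic $y$, there is a finite non-zero absolutely continuous measure on $X_y$ which descends.
\end{theorem}

We first find a volume form which descends but may have infinite mass, and then cut it off.

Fix a resolution $\wh X\to X$ over $k_0$ which is an isomorphism over $U$, with $\wh X\setminus U$ a simple normal crossing divisor. Let $E=\sum E_j$ be its horizontal part. Write $a(\cdot)$ for log discrepancies with respect to $(\wh X,E)$, or with respect to its fibre over a generic point.

Let $\cV$ be the set of valuations $t\ord_P$, where $t\in\Q_{>0}$ and $P$ is a horizontal prime divisor over $X$ defined over $k_0$. For such a valuation $v$ and generic $y$, the components $P'$ of $P_y$ give valuations $v'=t\ord_{P'}$ on $X_y$; we write $v'|v$. The map $f_*v=v\circ f^*$ is a finite-to-one surjection $\cV\to\cV$. The value groups of all the valuations in the grand orbit of $v$ generate a subgroup of $\Q$. Let $b(v)\ge0$ be the infimum of its positive elements. Clearly $b(f_*v)=b(v)$.

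Choose a smooth metric on $K_{\wh X_y}+E_y$ with curvature $\theta$. It defines a measure $\Omega_{\log}$, locally comparable to $\prod|z_j|^{-2}dV$, where $E_j=\{z_j=0\}$. A \emph{volume form} on $X_y$ is a measure $\Omega=\exp(\varphi)\,\Omega_{\log}$ with $\varphi$ quasi-plurisubharmonic on $\wh X_y$. Let $P'=\{z=0\}$ be a prime divisor on a smooth model. Let $A_\Omega(\ord_{P'})$ be the largest $c$ such that $\Omega=O(|z|^{2c-2})\,dV$ near a general point of $P'$, and extend $A_\Omega$ homogeneously. Then
\begin{equation}\label{eq-A}
A_\Omega(v')=a(v')+v'(\varphi),
\end{equation}
where $v'(\varphi)$ is the generic Lelong number. So $A_\Omega(v')$ is upper semi-continuous in $\varphi\in L^1$. Near a general point of a divisor, a finite map has the form $z\mapsto z^k$. This gives
\begin{equation}\label{eq-funct}
A_{f^*\Omega}(v')=A_\Omega(f_*v'),\qquad A_{f_*\Omega}(w')=\min_{f_*v'=w'}A_\Omega(v'),
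\end{equation}
and the same formulas hold for any generically finite dominant map.

Let $\cP_y$ be the set of volume forms with $\theta+dd^c\varphi\ge0$ and $A_\Omega(v')\ge b(v)$ for all $v'|v\in\cV$. Given the second condition, the first just says that the local densities of $\Omega$ on $U_y$ have plurisubharmonic (psh) logarithm. This property is stable under sums and extends across subsets of codimension $2$. Therefore
$$f^*\cP_{g(y)}\subseteq\cP_y,\qquad f_*\cP_y\subseteq\cP_{g(y)}.$$
Moreover, the subset of $\cP_y$ defined by $\sup\varphi=0$ is compact in $L^1$.

We shall twice use Koll\'ar's Shafarevich map \cite[Theorem 4.1]{Kol93}. For any quotient $G$ of $\pi_1(U_y)$, there is a fibration of $U_y$ which contracts a subvariety $V$ through a very general point if and only if $V$ has \emph{finite image} in $G$. By the image of $V$ we mean that of the fundamental group of its normalization.

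\begin{lemma}\label{lem-form}
Suppose $e>1$. For generic $y$, some $\Omega\in\cP_y$ descends.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $G_n$ be the monodromy group of the \'etale cover $f^{-n}(U_y)\to U_y$, where the preimage is taken in $X$. It has one component for each point of $g^{-n}(y)$. Consider the Shafarevich map for the image of $\pi_1(U_y)$ in $\varprojlim G_n$. A subvariety $V$ has finite image exactly when the covers $f^{-n}(V)\to V$ have monodromy groups of bounded order over the generic point of $V$. This condition is algebraic, and it passes from $V$ to the components of $f^{-1}(V)$. So these maps are canonical. They are not constant, since $|G_n|\ge e^n$. By Lemma \ref{lem-can}, no curve through a very general point $x\in U_y$ has finite image.

\emph{Step 2.} Let $p_n:X'_n\to\wh X_y$ be a smooth projective model of the Galois cover with group $G_n$, \'etale over $U_y$. We claim that for each $\epsilon>0$, some $K_{X'_n}+\epsilon p_n^*H$ is pseudo-effective.

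If not, then by \cite{BDPP13} each of these classes is negative on a covering family of curves. By the theorem of Miyaoka and Mori, $X'_n$ is covered by rational curves $\ell_n$ with $p_n^*H\cdot\ell_n\le2r/\epsilon$. We may assume that $C_n=p_n(\ell_n)$ passes through $x$ for all $n$. Both $H\cdot C_n$ and $\deg(\ell_n\to C_n)$ are bounded, and the latter is the order of the image of $C_n\cap U_y$ in $G_n$. Curves of bounded degree fall into finitely many topologically trivial families, so they give finitely many conjugacy classes of subgroups of $\pi_1(U_y)$. Hence one of the $C_n$ has image of bounded order in infinitely many $G_m$. This contradicts Step 1.

\emph{Step 3.} Let $\omega\ge0$ represent $H$. A psh metric on $K_{X'_n}+\epsilon p_n^*H$ gives a measure $\Omega'$ on $X'_n$ with bounded density, whose logarithm has $dd^c\ge-\epsilon p_n^*\omega$ locally. Let $w=t\ord_P$ be an extension to $X'_n$ of some $v'|v$. The inertia group of $w$ is cyclic. So the value group of $w$ is generated by those of the extensions of $v'$ to the fibres over $g^{-n}(y)$. Hence $A_{\Omega'}(w)\ge t\ge b(v)$.

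By \eqref{eq-funct}, $(p_n)_*\Omega'=\exp(\varphi_\epsilon)\Omega_{\log}$ satisfies $A\ge b$, and $\theta+\epsilon\omega+dd^c\varphi_\epsilon\ge0$. Normalize by $\sup\varphi_\epsilon=0$ and let $\epsilon\to0$. Any limit lies in $\cP_y$.

So $\cP_y\ne\emptyset$ for all generic $y$. Choose $\Omega_n\in\cP_{g^n(y)}$ and normalize the forms $(f^n)^*\Omega_n\in\cP_y$ in the same way. A subsequence converges almost everywhere to an element of $\cP_y$, which descends.
\end{proof}

Next we show that the mass can be infinite only along a super-attracting set. We use the theorem of Izumi and Rees \cite{Ree89}: two divisorial valuations with the same centre on a normal variety are bounded by constant multiples of each other on the local ring of the centre.

\begin{lemma}\label{lem-Z}
Suppose $e>1$. There is a closed subset $Z\subsetneq X$ with horizontal components such that every $\Omega\in\cP_y$ is finite on compact subsets of $X_y\setminus Z$, and such that the following holds for some iterate $F=f^s$. Each component $Z_1$ of $Z$ satisfies $F^{-1}(Z_1)=Z_1$ and is the centre of a divisorial valuation $v_0$ with $v_0((F^n)^*I_Z)\to\infty$.
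\end{lemma}

\begin{proof}
Let $A_{\min}(v)$ be the infimum of $A_\Omega(v')$ over all generic $y$, all $\Omega\in\cP_y$ and all $v'|v$. Then $A_{\min}\ge b$. Every $w'|f_*v$ has the form $f_*v'$, for some $v'|v$ on some generic fibre. So pulling back and pushing forward in \eqref{eq-funct} gives $A_{\min}(f_*v)=A_{\min}(v)$.

Put $c_j=A_{\min}(\ord_{E_j})$. For $\Omega\in\cP_y$ we have $\varphi\le\sum c_j\log|z_j|^2+O(1)$ locally. With \eqref{eq-A}, this gives
$$\Omega=O\Big(\prod|z_j|^{2c_j-2}\Big)dV,\qquad A_{\min}(v)\ge a(v)+\sum c_jv(E_j).$$
Let $Z$ be the union of the images of the $E_j$ with $c_j=0$. The first estimate proves the finiteness of $\Omega$ away from $Z$.

Let $\Sigma=\{v\in\cV\mid A_{\min}(v)=0\}$. By the second estimate, each $v\in\Sigma$ has $a(v)=0$. So it is a monomial valuation at a stratum of $E$, and all the $E_j$ through this stratum have $c_j=0$. Thus $Z$ is the union of the centres of the elements of $\Sigma$. Each component of the preimage of the centre of $v$ is the centre of a preimage of $v$. Since $f_*^{-1}\Sigma=\Sigma$, we get $f^{-1}(Z)=Z$. Choose $F$ so that $F^{-1}$ fixes each component.

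Let $(\OO,\fm)$ be the local ring of a component $Z_1$, and fix $v_0=\ord_{E_j}\in\Sigma$ centred at $\fm$. Let $w\in\Sigma$ be centred at $\fm$, with largest weight $t$. The $E_i$ through its stratum have centre $Z_1$, because $Z_1$ is a component of $Z$. So $w(\fm)\ge t$. Also $w$ is at most $t$ times the order of vanishing along the stratum. There are finitely many strata, so Izumi--Rees gives a constant $C$, independent of $w$, with
\begin{equation}\label{eq-iz}
w\le C\,w(\fm)\,v_0\quad\text{on }\OO.
\end{equation}

Put $\fm_n=(F^n)^*\fm\cdot\OO$. The sequence $v_0(\fm_n)$ is non-decreasing. Suppose it is bounded. If $F^n_*w=v_0$, then $w\in\Sigma$ is centred at $\fm$, and \eqref{eq-iz} gives
$$v_0(\fm)=w(\fm_n)\le C\,w(\fm)\,v_0(\fm_n).$$
So $w(\fm)\ge c>0$, with $c$ independent of $n$ and $w$. Let $h\in\fm$, and let $h_i\in\OO$ be the $i$-th coefficient of its characteristic polynomial for the finite extension $(F^n)^*:\OO\to\OO$. Then $v_0(h_i)\ge ci$. By Izumi--Rees, $h_i^M$ is integral over $\fm^i$, for an integer $M$ independent of $n$, $h$ and $i$. The characteristic equation and the valuative criterion show that $h^M$ is integral over $\fm_n$.

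Hence $\fm^M$ is integral over every $\fm_n$, and the Samuel multiplicities of the $\fm_n$ are bounded. But the multiplicity of $\fm_n$ is $(\deg F/\deg F|_{Z_1})^n$ times that of $\fm$. So $\deg F=\deg F|_{Z_1}$. Then a general point of $Z_1$ has $\deg F$ preimages, and $f$ is \'etale at the generic point of every $f^i(Z_1)$. All valuations in the grand orbit of $v_0$ therefore have value group $\Z$. This gives $1=b(v_0)\le A_{\min}(v_0)=0$, which is absurd.
\end{proof}

The fibres along an orbit may degenerate. So we need a weak Poincar\'e inequality which is uniform on the Chow variety. Here $\omega$ is the Fubini--Study form and $\vol$ is the measure $\omega^r$.

\begin{lemma}\label{lem-poin}
Fix $M,r,d$. There is $\epsilon_0\in(0,1/2)$ such that for all $\epsilon,C_1>0$ there is $C_2>0$ with the following property. Let $V\subseteq\PP^M$ be a subvariety of dimension $r$ and degree $d$. Let $\psi$ be a smooth real function on a dense Zariski open subset of $V_{\rm reg}$ with $\int d\psi\wedge d^c\psi\wedge\omega^{r-1}\le C_1$. Then for all $t$,
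$$\vol\{\psi\le t\}\ge\epsilon\quad\Longrightarrow\quad\vol\{\psi\le t+C_2\}\ge\epsilon_0.$$
\end{lemma}

\begin{proof}
The Chow variety is compact. So there are $c>0$ and finitely many linear projections $p:\PP^M\dashrightarrow\PP^r$ such that every $r$-cycle of degree $d$ has distance at least $c$ from the centre of one of them. At this distance, $p^*\omega^r\le C_0\,\omega^r$ for some $C_0\ge1$. Put $\epsilon_0=1/(4C_0)$.

If the lemma fails, there are $V_j$ and $\psi_j$ with $\vol\{\psi_j\le0\}\ge\epsilon$ and $\vol\{\psi_j\le j\}<\epsilon_0$. Passing to a subsequence, one projection $p$ serves for all $j$, and $V_j$ converges to a cycle $V_\infty$. Each $V_j\to\PP^r$ is an unramified covering of degree $d$ outside a discriminant hypersurface of bounded degree. We may assume that these hypersurfaces converge. In the complement of their limit, choose a relatively compact domain $O$ with smooth boundary and volume greater than $1/2$, such that $V_\infty$ has volume less than $\epsilon/2$ outside $p^{-1}(O)$. The same then holds for $V_j$ when $j\gg0$.

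So $\{\psi_j\le0\}$ has volume at least $\epsilon/(2d)$ in some connected component $O_j$ of $V_j\cap p^{-1}(O)$. By the Cauchy estimates, $\omega$ and $p^*\omega$ are uniformly equivalent on $O_j$. The domain $O$ has finitely many coverings of degree at most $d$. So the Poincar\'e inequality holds on $O_j$ with a uniform constant.

The function $\min\{1,\max\{\psi_j/j,0\}\}$ lies in $W^{1,2}(O_j)$, since analytic subsets are removable. Its energy tends to $0$, and it vanishes on a set of volume at least $\epsilon/(2d)$. So it tends to $0$ in $L^2$. Hence $\vol\{\psi_j\le j\}\ge\vol(O_j)-o(1)\ge2\epsilon_0-o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-meas}]
Take $\Omega$ and $Z$ from Lemmas \ref{lem-form} and \ref{lem-Z}. If $Z=\emptyset$, then $\Omega$ is finite and we are done. Otherwise replace $f$ by $F$. By Lemma \ref{lem-model}(2), applied to each component, we may assume that all fibres of $Z\to Y$ have dimension less than $r$. This changes neither the generic fibres of $\pi$ nor the local rings of the components of $Z$.

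\emph{Step 1: an expanded function.} Let $w$ be a Rees valuation of $I_Z$. Its centre $\xi$ lies in a component $Z_1$. Realize $v_0$ as a divisor on a smooth model and choose a point of this divisor over $\xi$. The order of vanishing at that point is at least $v_0$. So $w\ge cv_0$ on $\OO_{X,\xi}$ for some $c>0$, by Izumi--Rees. Hence $w((f^n)^*I_Z)\to\infty$. After iteration, $f^*I_Z$ is integral over $I_Z^8$.

Take $H$ very ample such that $H\otimes I_Z$ is generated by sections $s_i$. Put $u=\log\sum|s_i|^2$, scaled so that $u\le-1$. Then $dd^cu\ge-\omega$ and $u\circ f\le8u+O(1)$. The function $\chi=(-u)^{1/3}$ is an exhaustion of $X\setminus Z$, and
\begin{equation}\label{eq-chi}
\chi\circ f\ge2\chi-C,\qquad d\chi\wedge d^c\chi\le T:=\omega-dd^c(-u)^{2/3}.
\end{equation}
The second inequality is a direct computation. Here $T$ is a closed positive current in the class of $H$.

\emph{Step 2: the energy bound.} For a function $\psi$ on a generic fibre $X_y$, let $\EE_n\psi(x)$ be the mean of $\psi$ over the $e^n$ points $x'\in X_y$ with $f^n(x')=f^n(x)$. Let $S_n\subset X_y\times X_y$ be the set of such pairs, with projections $p_1$ and $p_2$. Since $H\in(f^n)^*\N^1(X)$, we have $p_1^*H\equiv p_2^*H$ on $S_n$. By the Cauchy--Schwarz inequality,
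\begin{align*}
\int_{X_y}d\EE_n\chi\wedge d^c\EE_n\chi\wedge\omega^{r-1}&\le e^{-n}\int_{S_n}p_2^*T\wedge p_1^*\omega^{r-1}\\
&\le e^{-n}(p_1^*H)^r\cdot S_n=H^r\cdot X_y.
\end{align*}
This bound is independent of $n$ and $y$.

\emph{Step 3: recurrence.} We claim that there is $t$ such that
\begin{equation}\label{eq-rec}
\vol\{x\in X_y\mid\EE_n\chi(x)\le t\}\ge\epsilon_0\quad\text{for all $n$ and all generic $y$.}
\end{equation}
Any limit of the cycles $X_y$ lies in a fibre of $\pi$, so it has volume at least $1$ outside $Z$. By compactness, \eqref{eq-rec} holds for $n=0$ and all large $t$.

Suppose it holds for $n-1$. By \eqref{eq-chi},
$$2\,\EE_n\chi\le(\EE_{n-1}\chi)\circ f+C.$$
On $X$ we have $f^*\omega\le C'\omega$ for a constant $C'$. So the subset of $X_y$ where $\EE_n\chi\le(t+C)/2$ has volume at least $\epsilon:=\epsilon_0/(C')^r$. By Step 2 and Lemma \ref{lem-poin}, the subset where $\EE_n\chi\le(t+C)/2+C_2$ has volume at least $\epsilon_0$. The constant $C_2$ is independent of $t$, $n$ and $y$. So the induction works once $t\ge C+2C_2$.

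\emph{Step 4: the cut-off.} Fix $y$, and let $\psi$ be the characteristic function of the compact set $\{\chi\le2t\}\subset X_y\setminus Z$. Then $\psi\in L^2(\Omega)$. Since $\Omega$ descends, $\EE_n$ is the orthogonal projection of $L^2(\Omega)$ onto the functions pulled back by $f^n$. These subspaces decrease, so $\EE_n\psi$ converges in $L^2(\Omega)$ to a function $h$ which descends.

On the set \eqref{eq-rec} we have $\EE_n\psi\ge1/2$. The $\Omega$-measure of this set is bounded below, because $\Omega$ has positive density almost everywhere. So $h\ne0$, and $h^2\Omega$ is the required measure.
\end{proof}

\section{Semi-abelian covers of the fibres}\label{sec-cov}

We keep Setting \ref{set2} and assume $e>1$. Let $y$ be generic. A \emph{cover} of $X_y$ will mean the normalization $X'$ of $X_y$ in a connected finite \'etale cover $U'\to U_y$. We write $\Delta'$ for the preimage of $\Delta$. The main result of this section is:

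\begin{theorem}\label{thm-cov}
For all sufficiently large covers $X'$, the quasi-Albanese map of $U'$ is birational. The targets of these maps are either all algebraic tori or all abelian varieties.
\end{theorem}

A cover of $X_y$ is also a cover of $X_{g(y)}$, and every cover of $X_{g(y)}$ is dominated by one of $X_y$. So Lemma \ref{lem-can} has the following consequence.

\begin{itemize}
\item[$(*)$] Suppose each cover carries a fibration which is defined algebraically and intrinsically in terms of $(X',\Delta')$. Suppose that, on passing to larger covers, the fibres only shrink or only grow. Then for all sufficiently large covers these fibrations are induced by one canonical fibration of $X_y$. So they are constant or birational.
\end{itemize}

Indeed, take a Galois cover on which the dimension of the fibres has stabilized, and divide by the Galois group.

\begin{lemma}\label{lem-kod}
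The logarithmic Kodaira dimension satisfies $\bar\kappa(U')\le0$ for every cover.
\end{lemma}

\begin{proof}
As $\bar\kappa$ is invariant under finite \'etale covers, we may take $U'=U_y$. Logarithmic $m$-canonical forms on $U_{g(y)}$ pull back to such forms on $U_y$, since they extend across codimension $2$. The two spaces have the same dimension, the varieties being conjugate. So $f^*$ is bijective on them. Thus the logarithmic Iitaka fibrations are canonical and factor through $f$. They are not birational, because $e>1$. So they are constant.
\end{proof}

\begin{lemma}\label{lem-rep}
If $b_1(U')=0$ for every cover, then every complex linear representation of $\pi_1(U_y)$ has finite image.
\end{lemma}

\begin{proof}
Call a representation \emph{admissible} if the Zariski closure of its image has semisimple or trivial identity component. This class is stable under direct sums, and under restriction to and induction from subgroups of finite index. Call a subvariety \emph{small} if it has finite image under every admissible representation.

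Choose an admissible $\varrho$ whose Shafarevich map has fibres of minimal dimension. For any admissible $\varrho'$, the sum $\varrho\oplus\varrho'$ has the same Shafarevich map. So this map is the fibration with the largest small general fibres. A finitely generated subring of $\C$ embeds in some $\Z_\ell$. Hence smallness can be tested on continuous $\ell$-adic representations of the \'etale fundamental group, and it is compatible with $\Aut(\C/k_0)$. It is compatible with $f$, because $\pi_1(U_y)$ has finite index in $\pi_1(U_{g(y)})$. So these fibrations are canonical.

Suppose they are birational. Then $\varrho$ is \emph{big}: it has infinite image on every positive-dimensional subvariety through a very general point. By \cite[Theorem A]{CDY22}, a normal quasi-projective variety with a big Zariski dense representation in a semisimple complex algebraic group is of log general type. Applied to a suitable $U'$, this contradicts Lemma \ref{lem-kod}.

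So all admissible representations have finite image. Given any representation, let $G^0$ be the identity component of the Zariski closure of its image. Dividing by the radical shows that $G^0$ is solvable. If $G^0\ne1$, some $\pi_1(U')$ has infinite image in $G^0/[G^0,G^0]$, and $b_1(U')>0$.
\end{proof}

\begin{lemma}\label{lem-aut}
If every complex linear representation of $\pi_1(U_y)$ has finite image, then $\Aut^0(X',\Delta')\ne1$ for some cover.
\end{lemma}

\begin{proof}
Write $X_n=X_{g^n(y)}$, $U_n=U_{g^n(y)}$ and $\Gamma_n=\pi_1(U_n)$. By Setting \ref{set2}, the universal cover $\wt U_n$ of $U_n$ is an open subset of $\wt U_0$, whose complement is analytic of codimension at least $2$. We have $\Gamma_0\subset\Gamma_1\subset\cdots$, and $\Gamma_0$ has infinite index in $\Gamma_\infty:=\bigcup\Gamma_n$.

\emph{Step 1: a metric on $H$.} Let $\mu$ be the measure of Theorem \ref{thm-meas}, scaled to have mass $H^r\cdot X_0$. In a big class on a compact K\"ahler manifold, every non-pluripolar measure whose mass is the volume of the class equals $\langle\eta^r\rangle$ for a unique closed positive current $\eta$ \cite[Theorem A]{BEGZ10}. If the class is nef, then $\eta$ has zero Lelong numbers \cite[Theorem 1.1]{DDL18}. Let $\eta=\omega+dd^c\phi$ be the solution for $\mu$ and $H$ on $\wh X_y$. By Skoda's theorem, $\exp(-m\phi)$ is integrable for every $m$.

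Both $\mu$ and the ample class $H$ descend. So we can solve the same equation on a resolution of $X_n$ and pull the solution back. By uniqueness, $\eta$ descends. Hence its lift to $\wt U_n$ is $\Gamma_n$-invariant.

\emph{Step 2: a Hilbert space.} Let $\mathcal H_m$ be the space of holomorphic sections $s$ of $K_{\wt U_0}+mH$ with $\int_{\wt U_0}|s|^2\exp(-m\phi)<\infty$. For $\gamma\in\Gamma_n$, the induced metric on $\gamma^*H-H$ has zero curvature on the simply connected manifold $\wt U_n$. So $\gamma$ lifts to an isometry of $H$. By Hartogs' theorem, this lift acts unitarily on $\mathcal H_m$.

We claim that some $\mathcal H_m$ generates the $1$-jets at some point. The preimage in $\wt U_0$ of an affine open subset of $U_0$ is Stein. Fix a point $\wt x$ in it. By H\"ormander's estimates, for large $m_0$ the $1$-jets at $\wt x$ are generated by sections $s$ of $K+m_0H$ which are square integrable for the smooth metric on $H$. Being square integrable, they extend to $\wt U_0$. Apply the mean value inequality on the disjoint lifts of a small ball around $x\in U_0$. It gives
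$$\sum_{x'\mapsto x}|s|^2(x')\le C\operatorname{dist}(x,E_y)^{-2r},$$
for smooth metrics on $\wh X_y$. Choose $\sigma\in H^0(X_0,kH)$ which vanishes on $X_0\setminus U_0$ but not at the image of $\wt x$. The corresponding sum for $s\sigma^r$ is bounded. As $\exp(-m\phi)$ is integrable, $s\sigma^r\in\mathcal H_m$ for $m=m_0+rk$. This proves the claim.

\emph{Step 3: a Lie group.} Let $(s_i)$ be an orthonormal basis of $\mathcal H_m$. The Bergman form $dd^c\log\sum|s_i|^2$, computed in local frames, is a K\"ahler metric on the complement $M_0$ of a proper analytic subset of $\wt U_0$. Each $\gamma\in\Gamma_n$ is an isometry of $M_0\cap\wt U_n$. Removing an analytic subset does not change the length metric, so $\gamma$ extends to the metric completion of $M_0$.

Let $M$ be the union of the open sets $\gamma M_0$, $\gamma\in\Gamma_\infty$, in the completion. It is a connected Riemannian manifold. By the Myers--Steenrod theorem, its isometry group $G$ is a Lie group acting properly. It contains $\Gamma_\infty$, and $\Gamma_0$ is discrete in it.

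The lift $\wt\mu$ of $\mu$ to $M_0$ is a $\Gamma_\infty$-invariant measure on $M$. Suppose $\Gamma_\infty$ is discrete. Choose a relatively compact ball $O\subset M_0$ with $\wt\mu(O)>0$. It meets only finitely many of its translates, say $k$. The translates indexed by $\Gamma_0\backslash\Gamma_\infty$ then cover each point of $\Gamma_0\backslash M$ at most $k$ times. So $[\Gamma_\infty:\Gamma_0]\,\wt\mu(O)\le k\,\mu(U_0)<\infty$, which is false. Hence $\Gamma_\infty\cap G^0$ is not discrete.

\emph{Step 4: automorphisms.} By assumption, the kernel $\Gamma'$ of the adjoint action of $\Gamma_0$ on the Lie algebra of $G$ has finite index. It centralizes $G^0$. Let $X'$ be the corresponding cover. Every $\gamma\in\Gamma_n\cap G^0$ normalizes $\Gamma'$, so it defines an automorphism of $X'$ over $X_n$. This automorphism preserves $\Delta'$ and the numerical class of $H$, since both come from $X_n$.

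As $\Gamma'$ is discrete and $\Gamma_\infty\cap G^0$ is not, we obtain infinitely many such automorphisms. The automorphisms of $(X',\Delta')$ fixing an ample class form an algebraic group of finite type. So this group has positive dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cov}]
Suppose first that $b_1(U')=0$ for all covers. The group $\Aut^0(X',\Delta')$ acts on $X'_{\rm reg}\setminus\Delta'$, which has the same fundamental group as $U'$. After an isogeny, this action lifts to any larger cover. So $(*)$ applies to the fibrations by orbits. By Lemmas \ref{lem-rep} and \ref{lem-aut}, they are not birational. Hence some cover has a dense orbit.

The fundamental group of a homogeneous space of a connected algebraic group is virtually abelian. So $\pi_1(U_y)$ is virtually abelian. It is infinite, because it has subgroups of index $e^n$. Thus some cover has $b_1>0$, a contradiction.

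Now apply $(*)$ to the Stein factorizations of the quasi-Albanese maps. They are not constant, so these maps are generically finite for all large covers. Then $\bar\kappa(U')\ge0$, and so $\bar\kappa(U')=0$ by Lemma \ref{lem-kod}. By Kawamata's theorem \cite[Theorem 28]{Kaw81}, the quasi-Albanese map of a smooth variety with $\bar\kappa=0$ is dominant with irreducible general fibre. So it is birational. Finally, $(*)$ applied to $X'\dashrightarrow\Alb(X')$ shows that the abelian part of the target is trivial or everything.
\end{proof}

\section{Fibrations with semi-abelian fibres}\label{sec-split}

We now return from the fibres to the total space. Here $e=1$ is allowed.

\begin{theorem}\label{thm-split}
In Setting \ref{set2}, suppose the conclusion of Theorem \ref{thm-cov} holds.
\begin{enumerate}
\item In the torus case, $\kappa(X,\Delta)>0$.
\item In the abelian case, $\Delta=0$, and $g=\id$ after iteration. For generic $y$, the map $f|_{X_y}$ lifts along a finite morphism $A\to X_y$, \'etale in codimension $1$, to an endomorphism $\phi$ of an abelian variety. No eigenvalue of $\phi^*|_{H^1(A)}$ is an algebraic unit.
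\end{enumerate}
\end{theorem}

The covers of the fibres need not form a family over $Y$, but they do form one over $X$. Put $K=k_0(X)$. The base change to $K$ of the generic fibre of $U\to Y$ has a tautological $K$-point. So a small characteristic open subgroup of its geometric fundamental group defines a pointed cover over $K$. Let $S$ be the quasi-Albanese variety of this cover. Up to $K$-isogeny it is independent of the subgroup. The maps $(U_{\pi(x)},x)\dashrightarrow(U_{\pi(f(x))},f(x))$ respect base points. Therefore
\begin{equation}\label{eq-isog}
S\text{ and }f^*S\text{ are isogenous over }K.
\end{equation}
In particular, the local system $\mathbb V_x=H_1(S_x,\Q)$ satisfies $\mathbb V\cong f^*\mathbb V$ on a Zariski open subset of $X$.

\begin{lemma}\label{lem-triv}
Suppose $\mathbb V$ has finite monodromy. Let $\wt X\to X$ be the Galois cover given by the kernel of the monodromy, and $\wt X\to\wt Y\to Y$ the Stein factorization. Then $f$ lifts to $\wt X$ and $\wt Y$, and the lift normalizes the Galois group. Over $U$, the general fibre of $\wt X\to\wt Y$ has a birational quasi-Albanese map, and its first rational homology has trivial monodromy.
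\end{lemma}

\begin{proof}
Since $\mathbb V\cong f^*\mathbb V$, the kernel is its own preimage under $f_*$. So $f$ lifts and induces an automorphism of the Galois group.

Let $U'\to U_y$ be the Galois cover which defines $S_x$. A loop in $U_y$ acts on $\mathbb V_x$ through the linear part of the corresponding deck transformation of $U'$. So the fibre in question is $U'/T$, where $T$ consists of the deck transformations acting on $S_x$ by translations. It is birational to its quasi-Albanese variety $S_x/T$, and its first homology is $\mathbb V_x$. This local system becomes trivial on $\wt X$. As $\wt X\to\wt Y$ has connected fibres, it is trivial on an open subset of $\wt Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}(1)]
A torus splits over a finite extension, so Lemma \ref{lem-triv} applies. We write $f$ also for the lift. Let $\Lambda$ be the group of units on the geometric generic fibre of $\wt X\to\wt Y$ over $U$, modulo constants. By Hilbert's Theorem 90, a basis of $\Lambda$ is represented by functions $t_1,\dots,t_r\in\C(\wt X)$, and $\C(\wt X)=\C(\wt Y)(t_1,\dots,t_r)$.

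The map $t\mapsto D_t:=\operatorname{div}(t)^h$ embeds $\Lambda$ equivariantly in the group of divisors supported on the preimage $\wt\Delta$ of $\Delta$. After iteration, $f^*$ is diagonal on that group with positive integer entries. So $f$ is monomial on the fibres, and $f^*$ is diagonalizable on $\Lambda_\Q$. Its largest eigenvalue is the relative dynamical degree. By Lemma \ref{lem-delta}(1), this is $q:=\delta_f$.

Choose $t$ with $f^*D_t=qD_t\ne0$. Then $D_t\sim V$ for a vertical divisor $V$. The positive and negative parts of $V$ are bounded by a divisor pulled back from $\wt Y$. Since $\delta_g<q$, Lemma \ref{lem-cl} gives
$$q^n\|V\|=\|(f^n)^*V\|=o(q^n).$$
So a multiple of $D_t$ lies in $\Cl^0(\wt X)$. There it is killed by $f^*-q$, which is an isogeny by Lemma \ref{lem-delta}(3). Hence $D_t\sim_\Q0$, and some non-constant function on $\wt X$ has poles only in $\wt\Delta$. One of the coefficients of its characteristic polynomial over $\C(X)$ is non-constant and has poles only in $\Delta$.
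\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}(2)]
\emph{Step 1: isotriviality.} The functions fixed by some iterate of $f$ form a field $\C(B)$, which is algebraically closed in $\C(X)$. After iteration, $f$ fixes it pointwise. Since $\deg f>1$, Lemma \ref{lem-field} gives $\C(B)\subseteq\C(Y)$.

Choose a polarization of $S$, and let $\mathbf m$ be the rational map from $X$ to the coarse moduli space. The data in \eqref{eq-isog} are defined over a finitely generated field. Over such a field, an isogeny class contains finitely many abelian varieties, by Faltings \cite[Chapter VI]{FW84}. Each of them has finitely many polarizations of a given degree, up to isomorphism \cite{NN81}. So there are only finitely many maps $\mathbf m\circ f^n$. Hence $\mathbf m$ factors through $B$.

\emph{Step 2: $B=Y$.} Let $X_b$ and $Y_b$ be the normalized closures of the fibres over a generic point $b\in B$. By Lemma \ref{lem-delta}(1), $\delta_{f|_{X_b}}=\delta_f>\delta_g\ge\delta_{g|_{Y_b}}$. By Step 1, $\mathbb V$ has finite monodromy on $X_b$. The proof of Lemma \ref{lem-triv} applies to $X_b\to Y_b$. It gives $\wt X_b\to\wt Y_b$ and a Galois group $G$, which commutes with the lift of $f$ after iteration. The general fibre is birational to an abelian variety $A$.

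By the global invariant cycle theorem, there is an exact sequence
$$0\to H^1(\wt Y_b)\to H^1(\wt X_b)\to H^1(A)\to0.$$
So $\wt X_b\dashrightarrow\wt Y_b\times\Alb(\wt X_b)$ is generically finite. By Lemma \ref{lem-delta}, $f^*$ has an eigenvalue of modulus $\sqrt{\delta_f}$ on $H^1(\wt X_b)$ and none on $H^1(\wt Y_b)$.

Consider the sum of the primary components of $H^1(\wt X_b)$ for the irreducible rational polynomials with a root of this modulus. It is a non-zero $G$-stable Hodge substructure which injects into $H^1(A)$. So it defines an equivariant quotient $Q$ of $\Alb(\wt X_b)$ which is dominated by $A$. In particular $0<\dim Q\le r$.

The Stein factorization of $X_b\dashrightarrow Q/G$ is defined algebraically. It is independent of the lift, because two lifts have a common iterate. As in Lemma \ref{lem-can}, it is therefore defined over $k_0(b)$. We obtain an $f^*$-stable subfield of $\C(X)$ of transcendence degree $\dim B+\dim Q$, which is not contained in $\C(Y)$. Lemma \ref{lem-field} gives $\dim B+r\ge N$. So $\C(B)=\C(Y)$ and $g=\id$.

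\emph{Step 3: the fibres.} Now $X_b=X_y$, and its cover $\wt X_y$ is birational to $A=\Alb(\wt X_y)$. The induced endomorphism $\phi$ of $A$ has degree $\deg f>1$. Let $\phi_0$ be its linear part, and $A_1\ne0$ the identity component of the Zariski closure of $\bigcup\ker\phi_0^n$. The maps $X_y\dashrightarrow(A/A_1)/G$ define canonical fibrations. So $A_1=A$ by Lemma \ref{lem-can}.

If an eigenvalue were a unit, $\phi_0$ would be invertible on a non-zero quotient of $A$. This is incompatible with $A_1=A$. Moreover, a closed subset $T\subseteq A$ with $\phi^{-1}(T)=T$ is stable under translation by every $\ker\phi_0^n$. So it is empty or equal to $A$.

Let $W$ be the normalized graph of $\wt X_y\dashrightarrow A$. Since $\phi$ lifts to a finite endomorphism of $W$, the set of points of $A$ with positive-dimensional fibre in $W$ is $\phi^{-1}$-invariant. So it is empty, and we get a birational morphism $A\to\wt X_y$. It is an isomorphism, because nef and big divisors on $A$ are ample. The preimage of $\Delta$ in $A$ is also $\phi^{-1}$-invariant. So $\Delta=0$, and $A\to X_y$ is \'etale over the smooth locus.
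\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec-proof}

One case of Setting \ref{set} remains to be excluded.

\begin{lemma}\label{lem-e}
We have $e>1$.
\end{lemma}

\begin{proof}
Suppose $e=1$. Then $f:X_y\to X_{g(y)}$ is an isomorphism for generic $y$. Let $G=\Aut^0(X_y)$.

\textbf{Case $G=1$.} Work over an open subset of $Y$ on which $\pi$ is flat and the fibres have trivial $\Aut^0$. Write $x\sim x'$ if some isomorphism $X_{\pi(x)}\to X_{\pi(x')}$ sends $x$ to $x'$ and preserves the numerical class of $H$. The graphs of these isomorphisms form a bounded family. So $\sim$ is a constructible equivalence relation, and its classes meet each fibre in a finite set. Its generic quotient $X\dashrightarrow W$ is generically finite on $X_y$. Hence $\C(W)\not\subseteq\C(Y)$.

Let $x$ and $x'$ be general with $f^n(x)=f^n(x')$. The isomorphism $(f^n|_{X_{\pi(x')}})^{-1}\circ f^n|_{X_{\pi(x)}}$ preserves the class of $H$, because $H\in(f^n)^*\N^1(X)$. So $x\sim x'$. Therefore $\C(W)\subseteq L:=\bigcap_n(f^n)^*\C(X)$. By Lemma \ref{lem-field}, $\C(X)$ is finite over $L$. This contradicts $\deg f>1$.

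\textbf{Case $G$ has a non-trivial connected linear subgroup.} The orbits of the largest such subgroup define canonical fibrations. So this subgroup has a dense orbit. Let $X_y^\sharp$ be the functorial resolution of $X_y$, to which group actions and isomorphisms lift. A projective manifold on which a linear algebraic group has a dense orbit has big anti-canonical divisor \cite[Theorem 1.2]{FZ13}. So $-cK_{X_y^\sharp}-H$ is effective for some $c$, which is the same for all generic $y$. Then
$$(f^n)^*H\cdot H^{r-1}\cdot X_y\le-cK_{X^\sharp_y}\cdot H^{r-1}$$
for all $n$. So $\delta_{f|\pi}=1$, contradicting $\delta_f>\delta_g$.

\textbf{Case $G$ is a non-zero abelian variety.} By Lemma \ref{lem-can} again, $G$ has a dense orbit. So $X_y$ is an abelian variety, and Theorem \ref{thm-split}(2) applies with $\Delta=0$. It gives $\deg g=1$. Then $\deg f=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
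Pass to Setting \ref{set}. If $\kappa(X,R^h_{f^s})>0$ for some $s$, then Theorem \ref{thm-ram} gives (1); note that $X$ has not been modified in this case.

So assume $\kappa(X,R_{f^s}^h)=0$ for all $s$. By Lemma \ref{lem-cl}, for some $s>0$ there is a relation
$$(f^s)^*R^h_f\sim_\Q\sum_{i<s}a_i(f^i)^*R_f^h,\qquad a_i\in\Q.$$
By our assumption it is an equality of divisors. So $\Delta:=\Supp R^h_{f^s}$ satisfies $f^{-1}(\Delta)\subseteq\Delta$. Counting components gives $f^{-1}(\Delta)=\Delta$. Thus we are in Setting \ref{set2}, with $\kappa(X,\Delta)=0$.

By Lemma \ref{lem-e}, Theorem \ref{thm-cov} applies. Theorem \ref{thm-split}(1) excludes the torus case. So the conclusion of Theorem \ref{thm-split}(2) holds. It spreads out from generic to general fibres, and this is (2).
\end{proof}

\begin{example}\label{ex}
Let $\pi:X\to Y$ be a non-isotrivial abelian scheme of relative dimension $2$ over a smooth projective curve, with simple very general fibre $A$. Universal families over quaternionic Shimura curves are of this kind. Let $f$ be multiplication by $2$, so that $\delta_f=4$. It is not polarized, since $f|_Y=\id$. It is not quasi-abelian, since $Y$ has genus at least $2$.

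We check that $f$ is $\delta$-primitive. Suppose a fibration $\psi:X\dashrightarrow W$ with $\dim W<3$ keeps the dynamical degree of an iterate. Then $\psi|_A$ is not constant. The foliation defined by $\psi$ is invariant under translation by local sections of $2$-power order, and these are dense in $A$. As $A$ is simple, $\psi|_A$ is generically finite. By the same invariance, the foliation is regular and transverse to $\pi$ along all of $A$. So $\pi$ is isotrivial, a contradiction.

Hence ``strongly imprimitive'' cannot be omitted from Corollary \ref{corC}.
\end{example}

\section{Applications: Proofs of Theorem \ref{thmA} and Corollary \ref{corD}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Assume that $f$ is $\delta$-primitive. If $f_*$ fixes a $K_X$-negative extremal ray, then its contraction and its flip are $f$-equivariant \cite[Section 6]{MZ18}. After a birational step, the hypotheses of the theorem and $\delta$-primitivity still hold. So it suffices to show that every $K_X$-negative extremal ray $R$ is periodic.

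If an iterate of $f$ is polarized, then $X$ has finitely many contractible extremal rays and $f_*$ permutes them \cite[Theorem 1.1]{MZ20}. Otherwise, by the proof of Theorem \ref{thmB}, the conclusion of Theorem \ref{thm-split}(2) holds on an equivariant birational model $X'\to X$ with a morphism $\pi:X'\to Y$.

A vertical prime divisor $P$ of $X'$ is a component of $\pi^*B$ for some effective Cartier divisor $B$. Since $f^*\pi^*B=\pi^*B$, we have $(f^s)^*P=P$ for some $s>0$. As $\Delta=0$, it follows that $R_f=0$. So $f^*K_X=K_X$.

Let $\N^1_u\subseteq\N^1(X)_\Q$ be the sum of the primary components of $f^*$ whose eigenvalues are algebraic units. We claim that $f^*$ has finite order on $\N^1_u$. By Lemma \ref{lem-cl} and primary decomposition, a class in $\N^1_u$ lifts to some $L\in\Pic(X)_\Q$ which is killed by a polynomial in $f^*$ whose roots are units. On the other hand, $\Pic(A)_\Q$ is killed by the product of the characteristic polynomials of $\phi^*$ on $H^1(A)$ and $H^2(A)$. None of its roots is a unit. So $L$ is trivial in $\Pic(A)_\Q$. Hence its pullback to $X'$ is $\Q$-linearly equivalent to a vertical divisor, which is periodic. This proves the claim.

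Each ray $f_*^{-n}R$ is extremal and $K_X$-negative. By the cone theorem \cite[Theorem 1.1]{Fuj11}, it is spanned by a curve $\ell_n$ with $0<-K_X\cdot\ell_n\le2N$. Since $f^*K_X=K_X$,
$$f_*^{-n}[\ell_0]=\frac{K_X\cdot\ell_0}{K_X\cdot\ell_n}\,[\ell_n].$$
These classes have bounded denominators. So $\Z[f_*^{-1}]\cdot[\ell_0]$ is finitely generated, and the eigenvalues of $f_*$ on its span are units. Thus $[\ell_0]$ lies in the summand of $\N_1(X)$ dual to $\N^1_u$, and $R$ is periodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
We follow the deduction in \cite[Section 1]{MZ23}. We may assume that $X$ is normal. KSC is known for polarized endomorphisms, for quasi-abelian endomorphisms, and in dimension at most $2$; see \cite[Remark 1.6]{MZ23} for references. It is vacuous for strongly imprimitive endomorphisms. It holds for $f$ if it holds for an equivariant quotient with the same first dynamical degree \cite[Lemma 2.5]{MZ22}. The assertion now follows from Corollary \ref{corC} by induction on the dimension.
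\end{proof}

\end{document}
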